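\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newcommand{\qed}{\hfill\rule{2mm}{3mm}\medskip}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\RR}{{\bf R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\ent}{{\rm ent}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Cube root accuracy of the Hopf-Lax formula for one-dimensional asymmetric lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider one-dimensional exclusion processes with finite range jumps and speed change that preserve the Bernoulli measures and have a strictly convex flux. Neither attractiveness nor exact solvability is assumed. We prove that, from an arbitrary initial configuration, the height at time $t$ is given by the Hopf-Lax formula applied to the initial height, with an error of at most $t^{1/3+\e}$, as long as the relevant densities stay away from 0 and 1. The exponent $1/3$ cannot be lowered. It follows that initial fluctuations on any scale above the cube root, in particular the central limit scale, are carried along characteristics and into shocks by the rule that Sepp\"al\"ainen found for Hammersley's process. The proof rests on a differential inequality for a conditional entropy weighted by an exponential of the height.
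\end{abstract}

\section{Introduction}

This paper is about the amount of noise that an asymmetric conservative particle system adds to its own hydrodynamic evolution. In one dimension the expected answer is $t^{1/3}$ in time $t$, whatever the details of the dynamics and the initial state. Larger fluctuations should then come from the initial condition alone, and should obey the linearized hydrodynamic equation \cite{Sp}.

Sepp\"al\"ainen \cite{Se} established this picture for Hammersley's process on the central limit scale. He allowed general initial distributions and identified the limit also at shocks. He further suggested that $n^{1/3}$ is the right normalization along a characteristic, and left the rarefaction fan for later work. His proof uses two special features of the model: an exact microscopic variational formula, and the estimates of Baik, Deift and Johansson \cite{BDJ} for the random variables in that formula. Rezakhanlou \cite{Re2} proved a central limit theorem of the same kind for totally asymmetric simple exclusion (TASEP). Earlier results of Ferrari and Fontes \cite{FF} concern simple exclusion with product initial distributions.

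Our main theorem supplies a substitute for both special features in a general class of lattice gases. The macroscopic variational formula, evaluated on the actual microscopic initial height, predicts the height at time $t$ to within $t^{1/3+\e}$. This holds uniformly over initial configurations, before and after shocks form. The fluctuation theorem of \cite{Se} follows for the whole class. So does the predicted upper bound for fluctuations along characteristics and inside fans.

Published results with the exponent $1/3$ rely on further structure. Exact solvability gives limit laws for TASEP and nearest neighbor asymmetric exclusion \cite{Jo,MQR,ACH}. Couplings give the exponent in equilibrium for attractive processes with a microscopic concavity property \cite{BS,BKS}. Finite range exclusion without speed change can be compared with TASEP \cite{QV1,QS}. For lattice gases with speed change, Quastel and Valk\'o \cite{QV2} place the growth exponent of the equilibrium diffusivity between $1/4$ and $1/2$. Away from equilibrium, the law of large numbers past shocks has been proved under attractiveness \cite{Re1,BGRS}, or with a symmetric part whose strength grows with the scaling parameter \cite{FT}. Yau's method \cite{Ya} needs neither, but requires a smooth solution.

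We use no comparison with a solvable model. We read the configuration from left to right, and measure the relative entropy of each site conditionally on the sites to its left. This entropy is weighted by $e^{\kappa(\Phi-h)}$, where $h$ is the height and $\Phi$ is a solution of the Hamilton-Jacobi equation. The weight depends only on sites already read, so distant jumps can only lower the functional. Nearby jumps contribute a negative multiple of
\[
\kappa\,(a^4+3a^2v+3v^2),
\]
where $a$ is the deviation of the conditional density and $v$ is the conditional covariance of two neighbors. This form is positive definite in $(a^2,v)$, and so it controls the error in the flux. The error terms add up to $\kappa^3t$, which dictates the choice $\kappa=t^{-1/3}$.

Several ingredients come from elsewhere. Relative entropy with respect to a local equilibrium is due to Yau \cite{Ya}, and local entropy balances for asymmetric exclusion go back to Jensen and Varadhan \cite{Va}. De Lellis, Otto and Westdickenberg \cite{DOW} tested the entropy inequality of a conservation law against a function of the height. The quantity $\cT$ below is the commutator of Tartar \cite{Ta} that appears in their argument. Weighted relative entropies are used for shocks in \cite{KV}, and exponentials of the height in \cite{Ga}.

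{\it Organization of the paper.} Section 2 contains the model and the results. Section 3 introduces the weighted entropy and states the differential inequality. That inequality is proved in Section 5, after some estimates on conditional distributions in Section 4. Section 6 turns it into bounds on the height, and Section 7 completes the proofs of the theorems.

\section{Results}

The state of the process is $\eta\in\{0,1\}^\ZZ$. Fix $r\ge2$ and let $B_z=\{z+1,\dots,z+r\}$. A rate $c(\omega,\omega')\ge0$ is given for each pair of distinct patterns $\omega,\omega'\in\{0,1\}^r$ with equally many particles. In every block $B_z$, pattern $\omega$ is replaced by $\omega'$ at rate $c(\omega,\omega')$. The generator is $L=\sum_zL_z$, where $L_z$ accounts for the block $B_z$.

Let $\nu_\rho$ be the Bernoulli measure of density $\rho$, with expectation $E_\rho$, and let $\chi(\rho)=\rho(1-\rho)$. The flux is the polynomial
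\[
f(\rho)=E_\rho\sum_{\omega'}c(\omega,\omega')\sum_{i=1}^r i(\omega_i'-\omega_i),\qquad \omega=(\eta_1,\dots,\eta_r).
\]
We make three assumptions.

\begin{itemize}
\item[(A1)] There is a function $R$ such that, for all $\omega$,
\[
\sum_{\omega'}\{c(\omega',\omega)-c(\omega,\omega')\}=R(\omega_2,\dots,\omega_r)-R(\omega_1,\dots,\omega_{r-1}).
\]
\item[(A2)] There is $j<r$ such that $c(\omega,\omega')+c(\omega',\omega)>0$ whenever $\omega'\ne\omega$ is obtained from $\omega$ by exchanging coordinates $j$ and $j+1$.
\item[(A3)] $f''>0$ on $(0,1)$.
\end{itemize}

Assumption (A1) is the usual divergence condition, which makes every $\nu_\rho$ invariant \cite{QV2}. Assumption (A2) permits totally asymmetric jumps. Reflection of the lattice changes $f$ into $-f$, so the results cover $f''<0$ as well.

The height function satisfies $h(x,t)-h(x-1,t)=\eta_x(t)$, and $h(x,0)-h(x,t)$ is the net number of particles that have crossed the bond $(x,x+1)$ by time $t$. For $0\le\delta<1/2$ put
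\[
\Gamma_\delta(x,t)=\max_{\delta\le\rho\le1-\delta}\{\rho x-tf(\rho)\}.
\]
Thus $\Gamma_0(x,t)=tg(x/t)$, where $g$ is the convex dual of $f$. Let $V>1+\max|f'|$ be a constant, fixed in Section \ref{constr}, that bounds the speed of propagation. Define
\[
U_\delta(x,t)=\min_{y\in\ZZ:\,|y-x|\le Vt}\{h(y,0)+\Gamma_\delta(x-y,t)\},\qquad U=U_0 .
\]
Then $U$ is the Hopf-Lax formula for $\partial_tU+f(\partial_xU)=0$ with the microscopic initial height as data, and $U_\delta\le U$.

\begin{thm}\label{main}
Assume {\rm(A1)--(A3)}. Let $0<\delta<1/2$, $\e>0$ and $K<\infty$. There is $t_0$ such that for every initial configuration, every $x\in\ZZ$ and every $t\ge t_0$,
\[
\PP\bigl\{\,|h(x,t)-U(x,t)|>U(x,t)-U_\delta(x,t)+t^{1/3+\e}\bigr\}\le t^{-K}.
\]
\end{thm}

The term $U-U_\delta$ is present only because of densities near 0 and 1. It vanishes when a minimizer for $U_\delta$ has $(x-y)/t\in f'([\delta,1-\delta])$, since $\Gamma_\delta=\Gamma_0$ there. In particular, for a small $c=c(\delta)>0$ and large $t$,
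\begin{equation}\label{suff}
\begin{array}{l}
U(x,t)=U_\delta(x,t)\ \mbox{ if, on $[x-Vt,x+Vt]$, $h(\cdot,0)$ is within $ct$}\\
\mbox{of a function with slopes in $[2\delta,1-2\delta]$.}
\end{array}
\end{equation}
Indeed, add $\Gamma_\delta(x-y,t)$ to such a function. The sum grows at rate at least $\delta/2$ as $y$ moves away from the interval where $(x-y)/t\in f'([3\delta/2,1-3\delta/2])$.

\subsection{Fluctuations out of equilibrium}

Let $\bar h_0$ be a Lipschitz function with slopes in a compact subset of $(0,1)$. Set
\[
\bar h(x,t)=\min_y\{\bar h_0(y)+\Gamma_0(x-y,t)\},
\]
and let $I(x,t)$ be the set of minimizers. The point $(x,t)$ is a {\it shock} if $I(x,t)$ has more than one element. Consider a sequence $h^n$ of height processes with random initial states. Let $b_n$ satisfy $n^{1/3+\e}\le b_n=o(n)$ for some $\e>0$, and put
\[
\zeta_n(x,t)=b_n^{-1}\{h^n([nx],nt)-n\bar h(x,t)\}.
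\]

\begin{thm}\label{clt}
Assume {\rm(A1)--(A3)}. Suppose $\zeta_n(\cdot,0)$ converges in distribution, under uniform convergence on compact sets, to a continuous random function $\zeta_0$.

{\rm(i)} Let ${\cal A}\subseteq\RR\times(0,\infty)$ be a finite set, or a compact set without shocks. Then
\[
\sup_{(x,t)\in{\cal A}}\Bigl|\zeta_n(x,t)-\inf_{y\in I(x,t)}\zeta_n(y,0)\Bigr|\to0\quad\mbox{in probability.}
\]

{\rm(ii)} For $0<t_1<t_2$, $k<\infty$ and $1\le p<\infty$,
\[
\sup_{t_1\le t\le t_2}\int_{-k}^k\Bigl|\zeta_n(x,t)-\inf_{y\in I(x,t)}\zeta_n(y,0)\Bigr|^pdx\to0\quad\mbox{in probability.}
\]
\end{thm}

In particular, the finite-dimensional distributions of $\zeta_n$ converge to those of $\inf_{y\in I(x,t)}\zeta_0(y)$, including at shocks. Suppose the sites are initially independent with means $n\int_{(x-1)/n}^{x/n}\bar h_0'$, and $h^n(0,0)=\bar h_0(0)=0$. Then one takes $b_n=n^{1/2}$, and $\zeta_0(y)=B(\int_0^y\chi(\bar h_0'))$ for a two-sided Brownian motion $B$. The sense in which such a limit solves the linearized equation is explained in \cite{Se}.

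\subsubsection{Examples}
Finite range exclusion with nonzero drift and some nearest neighbor jumps is covered. So is the process in which a particle jumps from $x$ to a vacant site $x+1$ at rate $1+\beta(\eta_{x-1}+\eta_{x+2})$, for $-1/4\le\beta\le1/2$. It has the concave flux $\rho(1-\rho)(1+2\beta\rho)$, and it is not attractive unless $\beta=0$. To any example one may add arbitrary symmetric rates $c(\omega,\omega')=c(\omega',\omega)$.

\subsubsection{Characteristics and rarefaction fans}
Start from Bernoulli measures of densities $0<\rho_-\le\rho_+<1$ to the left and right of the origin, with $h(0,0)=0$. Let $f'(\rho_-)\le x/t\le f'(\rho_+)$. Then $h(y,0)+\Gamma_0(x-y,t)-\Gamma_0(x,t)$ is bounded below by a centered random walk plus $cy^2/t$, and it vanishes at $y=0$. Hence Theorem \ref{main} gives
\[
h(x,t)=tg(x/t)+O(t^{1/3+\e})
\]
with high probability. The same holds for the step $h(y,0)=y\vee0$ in the interior of its fan. For TASEP with step data the error is truly of order $t^{1/3}$ \cite{Jo}, so the exponent in Theorem \ref{main} is optimal. We do not identify the law of the error, nor prove a matching lower bound for each model.

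\subsubsection{Convexity cannot be dropped}
Let $s=\eta_{x-1}+\eta_{x+2}$. Let particles cross the bond $(x,x+1)$ to the right at rate $(1-2s)^+$ and to the left at rate $(2s-1)^+$. Then (A1) and (A2) hold, and $f(\rho)=\rho(1-\rho)(1-4\rho)$. The configuration $\one\{x\le0\}$ never moves. The entropy solution with these data has flux $\max f>0$ through the origin.

\subsection{Construction and the Hopf-Lax prediction}\label{constr}

We construct the process from Poisson clocks attached to the blocks \cite{Li}. Let $\cC_N$ be the set of configurations that are empty on $(-\infty,-N]$ and full on $[N,\infty)$. For such configurations we normalize $h(x)=\sum_{y\le x}\eta_y$. If $V$ is large enough, the construction has the following standard properties.

\begin{itemize}
\item[(P1)] Changing the initial configuration at distance more than $Vt-2$ from $x$ changes $h(x,t)-h(x,0)$ with probability at most $Ce^{-ct}$.
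\item[(P2)] A process started in $\cC_N$ stays in $\cC_M$ up to time $N$, where $M=(V+1)N$, except with probability $Ce^{-cN}$.
\item[(P3)] The variation of $h(x,\cdot)$ over a time interval of length $s$ is at most $r$ times a Poisson variable of mean $Cs$.
\end{itemize}

For a process started in $\cC_N$ and $0\le s\le T$, define
\[
W^\delta(s;x,T)=\min_{y\in\ZZ}\{h(y,s)+\Gamma_\delta(x-y,T-s)\}.
\]
This is the prediction of $h(x,T)$ that one would make at time $s$. We write $W(s)$ when $\delta$, $x$ and $T$ are understood. The goal is to show that $W(s)$ is nearly constant in $s$.

\section{The weighted entropy}

Fix $\delta_0>0$ and let $\delta\in[\delta_0,1/2)$. Unless stated otherwise, constants depend only on the rates and $\delta_0$. Throughout, $\theta$ is a large parameter,
\[
\kappa=1/\theta,\qquad \ell=[\log^2\theta].
\]

\subsection{Some identities}
Write $R_z=R(\eta_{z+1},\dots,\eta_{z+r-1})$, $w=R_1-R_0$ and $\bar R(p)=E_pR_0$. By (A1), $E_pL_0F=E_p[wF]$ for every function $F$ of the block $B_0$. Taking $F=\sum_{i\in B_0} i\eta_i$ gives
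\begin{equation}\label{Rf}
f=\sum_i{\rm Cov}_p(R_0,\eta_i)=\chi\bar R',\qquad\mbox{and hence}\qquad (\chi^2\bar R'')'=\chi f''+2f .
\end{equation}
Let $\xi_i=\eta_i-p$ and $G=\sum_{i<j}\xi_i\xi_j$, where the sum is over a finite set of sites that supports $F$. Then
\begin{equation}\label{second}
E_p[GF]=\tfrac12\chi(p)^2\,\partial_p^2E_pF .
\end{equation}

Given a density $u$, define $k$ by $1/k=(1-e^{-\kappa})^{-1}-u$, so that $k=\kappa+O(\kappa^2)$. Set
\[
\varpi_x=\prod_{i=1}^x(1-k(\eta_i-u)),\qquad A(p)=A_u(p)=E_p\Bigl[w\sum_{x=1}^r(\varpi_{x-1}-1)\Bigr].
\]
The function $A(p)/\kappa$ is smooth in $(p,u,\kappa)$ and equals $f(p)$ at $\kappa=0$. Under $\nu_u$ each factor of $\varpi$ has mean one, so the sum telescopes:
\begin{equation}\label{Au}
A(u)=E_u[R_0(1-\varpi_{r-1})]=\bar R(u)-\bar R(u^-).
\end{equation}
Here $u^-$ is the density whose log-odds are smaller by $\kappa$ than those of $u$.

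\subsection{The weight}
Fix an initial configuration in $\cC_N$ and a point $(x_0,T)$, and let $W(s)=W^\delta(s;x_0,T)$. The function
\[
\Phi^0(y,s)=W(0)-\Gamma_\delta(x_0-y,T-s)
\]
solves $\Phi^0_s+f(\Phi^0_y)=0$. Its slope lies in $[\delta,1-\delta]$ and has Lipschitz constant $C/(T-s)$ in $(y,s)$. Let $\Phi$ be its convolution in $y$ with a fixed smooth probability kernel, dilated so as to have support $[-\theta,\theta]$.

Consider a time $s\le T-\theta$, and let $\gamma$ be any number with
\begin{equation}\label{gam}
\kappa^2+\theta/(T-s)\le\gamma\le3 .
\end{equation}
Since $\Phi^0_y$ varies by $O(\gamma)$ over the support of the kernel,
\begin{gather*}
|\Phi_{yy}|+|\Phi_{ys}|\le C\kappa\gamma,\qquad |\Phi_{yyy}|+|\Phi_{yys}|\le C\kappa^2\gamma,\\
|\Phi_s+f(\Phi_y)|\le C\gamma^2,\qquad |\Phi_{ys}+f'(\Phi_y)\Phi_{yy}|\le C\kappa\gamma^2 .
\end{gather*}
Define the reference densities and their log-odds by
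\[
u_y=\frac{1-e^{-\kappa(\Phi(y,s)-\Phi(y-1,s))}}{1-e^{-\kappa}},\qquad \alpha_y=\log\frac{u_y}{1-u_y},
\]
and let $\nu$ be the product measure with means $u_y$. Write $\nabla$ for the lattice gradient and a dot for $\partial_s$. Then
\begin{equation}\label{reg}
|\nabla\alpha|+|\dot\alpha|\le C\kappa\gamma,\qquad|\nabla^2\alpha|\le C\kappa^2\gamma,\qquad|\dot\alpha+f'(u)\nabla\alpha|\le C(\kappa\gamma^2+\kappa^2\gamma).
\end{equation}

Let $\rho(\cdot)$ be the density as a function of the log-odds, and put $u=u_{y+1}$. Over the interval $[\alpha_{y+1}-\kappa,\alpha_{y+1}]$, the integral of $\rho(\cdot)$ is $\kappa(\Phi(y+1,s)-\Phi(y,s))$. By (\ref{Rf}) and (\ref{Au}), the integral of $f(\rho(\cdot))$ is $A_u(u)$. The midpoint rule therefore gives
\begin{equation}\label{Phis}
\kappa\Phi_s(y,s)=-A_u(u)+O(\kappa\gamma).
\end{equation}

The weight is $\psi_y=\exp\{\kappa(\Phi(y,s)-h(y))\}$. It is measurable with respect to $\cF_y=\sigma(\eta_i:i\le y)$, and
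\begin{equation}\label{rec}
\psi_y=\psi_{y-1}\bigl(1-k_y(\eta_y-u_y)\bigr),\qquad 1/k_y=(1-e^{-\kappa})^{-1}-u_y .
\end{equation}
On $\cC_M$ it decays geometrically outside $[-M,M]$, and
\begin{equation}\label{psiW}
\max_y\psi_y=e^{\kappa(W(0)-W(s))+O(1)},\qquad\sum_y\psi_y\le C(M+\theta)\max_y\psi_y .
\end{equation}

\subsection{Conditioned processes}
We need the entropy estimate also for the process conditioned on a rare event. Let
\[
\cG=\{\eta(s)\in S(s)\mbox{ for }0\le s\le T_1\}
\]
have positive probability, where $S(s)\subseteq\cC_M$ is a step function of $s$. Let $\mu=\mu_s$ be the law of $\eta(s)$ given $\cG$, and let $E$ be its expectation. This law is continuous in $s$. Between the steps of $S$ it is smooth and has constant finite support. Derivatives below are taken between steps.

A {\it move} is a triple $(z,\omega,\omega')$. For a given move, let $c=c(\eta)$ be its rate in configuration $\eta$, let $\eta'$ be the result, and put $\Delta F=F(\eta')-F(\eta)$. Let $H_s(\eta)$ be the probability of meeting the remaining constraints from $\eta$ at time $s$. The conditioned process has flows
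\[
q(\eta)=\mu(\eta)c(\eta)H_s(\eta')/H_s(\eta),
\]
in the sense that $\partial_sEF=\sum q\,\Delta F$. Here and below, an unlabeled sum runs over moves and configurations.

Put $\ent(q|m)=q\log(q/m)-q+m$. This function decreases when one passes to marginals, and
\begin{equation}\label{young}
(\sqrt q-\sqrt m\,)^2\le\ent(q|m),\qquad(q-m)t\le\ent(q|m)+m(e^t-1-t).
\end{equation}
The {\it cost} of the conditioning is $\cK=\sum\ent(q|c\mu)$. The backward equation for $H_s$ shows that $\partial_sE\log H_s=\cK$. Since $E\log H_s$ is continuous in $s$,
\begin{equation}\label{cost}
\int_0^{T_1}\cK\,ds=-\log\PP(\cG).
\end{equation}

For a move in $B_z$ let $\tilde\mu(\eta)=\mu(\eta')\nu(\omega)/\nu(\omega')$. A superscript $y$ denotes the marginal on $\cF_y$. The {\it dissipation} is
\[
\cJ=\sum\psi_z\,\ent(q^y|c\tilde\mu^y),\qquad y=z+2\ell+r .
\]

\subsection{The differential inequality}
Define the $\cF_z$-measurable variables
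\[
p_z=E[\eta_{z+1}|\cF_z],\qquad a_z=p_z-u_{z+1},\qquad v_z={\rm Cov}(\eta_{z+1},\eta_{z+2}|\cF_z).
\]
Let $e_z$ be the relative entropy of Bernoulli$(p_z)$ with respect to Bernoulli$(u_{z+1})$, so that $0\le e_z\le Ca_z^2$. Let $m_z=1/(\chi f'')(u_{z+1})$. For any family $Y_z$ put $\av{Y}=\sum_zE[\psi_zY_z]$, and set
\[
Z=\av m,\qquad\bar e=\av e/Z,\qquad Q=(\av{a^4+v^2}+\theta\cJ)/Z .
\]
Note that $Z$ is comparable to $\av1$, that $\bar e\le C$, and that $\bar e^{\,2}\le CQ$.

\begin{prop}\label{key}
Suppose $\sup_y\psi_y\le\Lambda$ on the support of $\mu_s$, and let $\gamma$ satisfy {\rm(\ref{gam})}. If $\theta\ge\theta_0$, then
\begin{align}
\partial_s\bar e&\le-c\kappa Q+C\kappa\gamma^2+C(1+\bar e/\gamma)\Lambda\cK/Z,\label{k1}\\
|\partial_s\log Z|&\le C\kappa(\sqrt Q+\gamma)+C\Lambda\cK/(\gamma Z).\label{k2}
\end{align}
The constants $c,C,\theta_0$ depend only on the rates and $\delta_0$.
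\end{prop}

\section{Estimates for conditional distributions}

Call a quantity {\it negligible} if for each $\e>0$, once $\theta$ is large enough, its absolute value is at most
\[
\e QZ+C_\e(\gamma^2Z+\theta\Lambda\cK).
\]
We use repeatedly that $1/2\le\psi_y/\psi_z\le2$ for $|y-z|\le3\ell$.

Let $\pi_z$ be the conditional law of $(\eta_{z+1},\dots,\eta_{z+r+1})$ given $\cF_z$, and let $\|\cdot\|$ be the total variation norm. Small constants $0<\e_1\le\e_0$ will be fixed later. Call site $z$
\begin{itemize}
\item {\it bad} if $\|\pi_z-\nu_{p_z}\|>\e_1$;
\item {\it near} if it is not bad and $|a_z|\le\e_0$;
\item {\it far} otherwise.
\end{itemize}
At a near site every pattern has $\pi_z$-probability at least $c$. There we put
\[
p=p_z,\qquad\sigma=v_z/\chi(p)^2,\qquad d_z=\|\pi_z-(1+\sigma G)\nu_p\|,
\]
with $G$ as in (\ref{second}) on the $r+1$ sites. Put $d_z=1$ at bad sites and $d_z=0$ at far sites. Then at every site
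\begin{equation}\label{dev}
\|\pi_z-\nu_{p_z}\|\le C(a_z^2+|v_z|+d_z),
\end{equation}
where $C$ may depend on $\e_0$.

\begin{lm}\label{static}
The quantity $\av{d^2}$ is negligible. So is $\av{\one\{\|\pi_z-\nu_{p_z}\|>\e\}}$, for each fixed $\e>0$.
\end{lm}

{\it Proof.} {\bf Step 1: exchangeability.} Let $\hat\pi_z$ be the conditional law of the next $2\ell$ sites given $\cF_z$. Let $D_z$ be the sum, over the nearest neighbor exchanges $\tau$ of these sites, of $\|\sqrt{\hat\pi_z\circ\tau}-\sqrt{\hat\pi_z}\|_2^2$.

By (A2), every exchange is a move of positive rate in at least one direction. For such a move, (\ref{young}) and (\ref{reg}) give
\[
\bigl(\sqrt{\mu^y(\eta')}-\sqrt{\mu^y(\eta)}\bigr)^2\le C\,\ent(q^y|c\tilde\mu^y)+C\,\ent(q^y|c\mu^y)+C\kappa^2\gamma^2\mu^y(\eta').
\]
Hellinger distance decreases under marginals. Hence $\av D\le C\ell(\cJ+\Lambda\cK+\kappa^2\gamma^2Z)$, and so $\ell^4\av D$ is negligible.

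A permutation of $2\ell$ sites is a product of at most $2\ell^2$ nearest neighbor exchanges. By convexity, the squared Hellinger distance between $\hat\pi_z$ and its symmetrization is therefore at most $4\ell^4D_z$.

{\bf Step 2: large covariances are rare.} Let $\rho^+$ and $\rho^-$ be the averages of $\eta$ over $(z,z+\ell]$ and $(z-\ell,z]$. Under an exchangeable law, the covariance of two sites is within $1/\ell$ of the variance of $\rho^+$. Thus
\[
|v_z|\le E[(\rho^+-\rho^-)^2|\cF_z]+1/\ell+C\ell^2\sqrt{D_z}.
\]
For large $\theta$ this gives
\[
\one\{|v_z|>\e\}\le C_\e\,\mu\bigl(|\rho^+-\rho^-|^2>\e/4\,\big|\,\cF_z\bigr)+C_\e\ell^4D_z .
\]
Now condition on $\cF_{z-\ell}$. Under the symmetrization of $\hat\pi_{z-\ell}$, the event on the right has probability at most $2e^{-c_\e\ell}$, by Hoeffding's inequality for sampling without replacement \cite{Ho}. Under $\hat\pi_{z-\ell}$ itself, its probability is then at most $4e^{-c_\e\ell}+8\ell^4D_{z-\ell}$. Since $e^{-c_\e\ell}\le\kappa^4\le\gamma^2$ for large $\theta$, the quantity $\av{\one\{|v|>\e\}}$ is negligible.

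{\bf Step 3: bad sites.} Let $b_z=E[\eta_{z+2}-\eta_{z+1}|\cF_z]$, so that $|b_z|\le C\sqrt{D_z}$. With the convention $0/0=0$,
\begin{equation}\label{filter}
p_{z+1}=p_z+b_z+\frac{v_z}{\chi(p_z)}(\eta_{z+1}-p_z),\qquad|v_z|\le\chi(p_z).
\end{equation}
Sampling the sites one at a time shows that
\[
\|\pi_z-\nu_{p_z}\|\le C\sum_{j<r}E\bigl[\,|v_{z+j}|+|b_{z+j}|\,\big|\,\cF_z\bigr].
\]
Steps 1 and 2 now give the second claim of the lemma. In particular, the bad sites make a negligible contribution to $\av{d^2}$.

{\bf Step 4: $v$ varies slowly.} We have $v_{z+1}=E[\eta_{z+2}\eta_{z+3}|\cF_{z+1}]-p_{z+1}(p_{z+1}+b_{z+1})$. Together with (\ref{filter}), this gives
\[
E[v_{z+1}-v_z|\cF_z]=-\frac{v_z^2}{\chi(p_z)}+O\bigl(\sqrt{D_z}+E[\sqrt{D_{z+1}}\,|\cF_z]\bigr).
\]
Summation by parts gives $\av{v_{z+1}^2-v_z^2}=O(\kappa)\av{v^2}$. Consequently
\[
\av{(v_{z+1}-v_z)^2}\le C\kappa\av{v^2}+C\av{v^2}^{1/2}\av D^{1/2}+2\av{|v|^3/\chi(p)} .
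\]
If $|v|\le\e$, then $|v|^3/\chi(p)\le C\e(a^4+v^2)$. This is clear when $p$ is bounded away from 0 and 1. Otherwise $|a|\ge c$, and $|v|^3/\chi(p)\le v^2\le\e^2$. By Steps 1 and 2, $\av{(v_{z+1}-v_z)^2}$ is negligible, and so is $\av{v^4}$.

At a near site, iterating (\ref{filter}) gives
\[
p_{z+i}=p+\chi(p)\sigma(\xi_{z+1}+\dots+\xi_{z+i})+O\Bigl(v_z^2+\sum_{j<r}(|b_{z+j}|+|v_{z+j}-v_z|)\Bigr)
\]
for $i\le r$. Multiplying these conditional probabilities, we get
\[
d_z^2\le Cv_z^4+C\sum_{j<r}E[D_{z+j}+(v_{z+j+1}-v_{z+j})^2|\cF_z].
\]
All terms on the right have been shown to be negligible. \qed

Young's inequality, the bound $\gamma\ge\kappa^2$ and the lemma show that the following are negligible too:
\begin{equation}\label{negl}
\gamma\av{a^2+|v|+d},\qquad\kappa\gamma\av{|a|},\qquad\kappa\av{a^4+v^2},\qquad\gamma\bar eZ .
\end{equation}

\section{Proof of Proposition \ref{key}}

\subsection{The time derivative}
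Let $i_x=\log\{\mu(\eta_x|\cF_{x-1})/\nu(\eta_x)\}$, so that $\av e=\sum_xE[\psi_{x-1}i_x]$. The derivative of $\log\mu(\eta_x|\cF_{x-1})$ has conditional mean zero. Hence
\begin{equation}\label{der}
\partial_s\av e=\av{\kappa\Phi_se_z-\dot\alpha_{z+1}a_z}+\sum q\,\Delta\Bigl(\sum_x\psi_{x-1}i_x\Bigr).
\end{equation}

We need some local notation. Let $\lambda_z$ be $\log(p_z/(1-p_z))-\alpha_{z+1}$, truncated to $[-1,1]$. Let $\nu^\lambda$ be the product measure with log-odds $\alpha_x+\lambda$, and let $u_x^\lambda$ be its means. Put $\Pi_x(\lambda)=\log E_\nu e^{\lambda(\eta_x-u_x)}$ and
\[
i_x^z=\log\frac{\mu(\eta_x|\cF_{x-1})}{\nu^{\lambda_z}(\eta_x)}=i_x-\lambda_z(\eta_x-u_x)+\Pi_x(\lambda_z).
\]
Define $\tilde F_z$, $\bar F_z$ and $F'_z$ as $\sum_{x\in B_z}(\psi_{x-1}-\psi_z)Y_x$, with $Y_x$ equal to $i^z_x$, $\Pi_x(\lambda_z)$ and $\lambda_z(\eta_x-u_x)$ respectively. Put $F_z=\tilde F_z-\bar F_z$.

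A move in $B_z$ does not change $\lambda_z$, nor $\psi_x$ for $x\le z$ or $x\ge z+r$. With $y_1=z+r$ and $y_2=z+2\ell+r$, the increment in (\ref{der}) is therefore
\begin{equation}\label{split}
\sum_{x>z+r}\bigl(\psi_{x-1}-\tfrac12\psi_z\one\{x\le y_2\}\bigr)\Delta i_x+\frac{\psi_z}2\sum_{y\in\{y_1,y_2\}}\log\frac{\tilde\mu^y}{\mu^y}+\Delta F_z+\Delta F_z' .
\end{equation}
We treat the four terms in turn.

{\it First term.} The weights are $\cF_{x-1}$-measurable and lie in $[0,\Lambda]$. Given $\cF_{x-1}$, let $\hat q$ be the law of $\eta_x$ under $q$. Let $\hat p$ and $\hat p'$ be its conditional laws under $\mu$ before and after the move. The $\hat q$-mean of $\Delta i_x$ is
\[
{\rm KL}(\hat q|\hat p)-{\rm KL}(\hat q|\hat p')\le{\rm KL}(\hat q|\hat p).
\]
By the chain rule for relative entropy, the first term contributes at most $\Lambda\cK$.

{\it Second term.} We use the identity
\[
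q\log(\tilde\mu/\mu)=\ent(q|c\mu)-\ent(q|c\tilde\mu)+c\tilde\mu-c\mu .
\]
The contribution is at most $\Lambda\cK-\cJ/2+\av{w^\nu}$, where for $\omega=\eta_{B_z}$
\[
w_z^\nu=\sum_{\omega'}\Bigl\{c(\omega',\omega)\frac{\nu(\omega')}{\nu(\omega)}-c(\omega,\omega')\Bigr\}.
\]
Let $\hat R_z=R_z-E_\nu R_z$. Since $E_\nu w_z^\nu=0$, assumption (A1) and (\ref{reg}) give
\[
w_z^\nu=\hat R_{z+1}-\hat R_z+\varrho_z-E_\nu\varrho_z,\qquad\varrho_z=-(\nabla\alpha)J^*+O(\kappa^2\gamma).
\]
Here $J^*(\omega)=\sum_{\omega'}c(\omega',\omega)\sum_ii(\omega_i-\omega_i')$ satisfies $E_pJ^*=f(p)$. By (\ref{dev}),
\[
E[\varrho_z|\cF_z]-E_\nu\varrho_z=-(\nabla\alpha)f'(u_{z+1})a_z+O\bigl(\kappa\gamma(a^2+|v|+d+\kappa\gamma)+\kappa^2\gamma|a|\bigr).
\]
Add the term $-\dot\alpha a$ from (\ref{der}). By (\ref{reg}) and (\ref{negl}), the total is $\kappa$ times a negligible quantity.

{\it Third term.} Write
\[
\sum q\,\Delta F_z=\sum_zE[w_z^\nu F_z]+\sum(q-c\tilde\mu)F_z(\eta')-\sum(q-c\mu)F_z(\eta).
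\]
We have $|F_z|\le C\kappa\psi_z\Sigma_z$ with $\Sigma_z=\sum_{x\in B_z}|i_x^z-\Pi_x(\lambda_z)|$. The conditional mean of $\Sigma_z^2e^{C\kappa\Sigma_z}$ is always bounded, and at near sites $\Sigma_z\le C(a^2+|v|+d+\kappa\gamma)$. Apply (\ref{young}) on $\cF_{z+r}$ with $t=\pm4F_z/\psi_z$. The last two sums are then at most
\[
\cJ/4+\Lambda\cK/4+C\kappa^2\av{a^4+v^2+d^2+\gamma^2}.
\]
In the first sum we replace $w_z^\nu$ by $\hat R_{z+1}-\hat R_z$. The error is $O(\kappa^2\gamma)\av{a^2+|v|+d+\gamma}$.

{\it Fourth term.} By (\ref{rec}),
\[
\sum_{x\in B_z}\psi_{x-1}(\eta_x-u_x)=-\sum_{x\in B_z}\frac{\psi_x-\psi_{x-1}}{k_x}=\frac{\psi_z-\psi_{z+r}}{k_{z+1}}+O(\kappa^2\gamma)\psi_z .
\]
A move changes neither $\psi_z$, nor $\psi_{z+r}$, nor the number of particles in the block. Thus $\Delta F'_z=O(\kappa^2\gamma|a_z|)\psi_z$, and $\Delta F_z'=0$ if $u$ is constant on $B_z$. Since $q\le2c\mu+\ent(q|c\mu)$, this term contributes $\kappa$ times a negligible quantity.

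It remains to collect terms. Define
\[
S_z(\lambda)=E_{\nu^\lambda}\Bigl[\hat R_z\sum_{x=z+1}^{z+r-1}\Bigl(\frac{\psi_{x-1}}{\psi_z}-1\Bigr)(\eta_x-u_x^\lambda)\Bigr],\qquad\cS_z(\lambda)=\int_0^\lambda S_z .
\]
We sum by parts in $\sum_zE[(\hat R_{z+1}-\hat R_z)(\psi_z+\tilde F_z)]$, subtract a telescoping sum, and use (\ref{Phis}). The result is
\begin{equation}\label{prod}
\partial_s\av e\le\av X-\cJ/4+\kappa\cdot\mbox{negligible},
\end{equation}
where, with $u=u_{z+1}$,
\begin{align*}
X_z=-A_u(u)e_z+\psi_z^{-1}E\Bigl[&\hat R_{z+1}(\psi_z-\psi_{z+1}+\tilde F_z-\tilde F_{z+1})-(\hat R_{z+1}-\hat R_z)\bar F_z\\
&-\psi_{z+1}\cS_{z+1}(\lambda_{z+1})+\psi_z\cS_z(\lambda_z)\Bigm|\cF_z\Bigr].
\end{align*}

\subsection{The local computation}

\begin{lm}\label{local}
For large $\theta$ we have $|X_z|\le C\kappa$ at all sites. At near sites, with $f''$ and $\chi$ evaluated at $u_{z+1}$,
\[
\Bigl|\frac{X_z}\kappa+\frac{f''}{12\chi}(a^4+3a^2v+3v^2)\Bigr|\le C\e_0(a^4+v^2)+C(\e_0)(d^2+\gamma^2),
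\]
where $C$ does not depend on $\e_0$. If $\e_1$ is small enough, depending on $\e_0$, then $X_z\le-c(\e_0)\kappa$ at far sites.
\end{lm}

{\it Proof.} Take $z=0$, and write $u=u_1$, $p=p_0$ and $\lambda=\lambda_0$.

{\bf Far sites.} The ratio $X_0/\kappa$ is a function of $\pi_0$, $\kappa$ and $u_1,\dots,u_{r+1}$. It extends continuously to $\kappa=0$ and to the closed simplex of laws $\pi_0$. Indeed, logarithms enter only through terms $s\log s'$ with $0\le s\le s'$, and $\lambda_0,\lambda_1$ are truncated. In particular, the ratio is bounded.

We evaluate it at $\kappa=0$, constant $u$, and $\pi_0=\nu_p$ with $0<p<1$. The two $\cS$ terms cancel. By translation invariance, $\hat R_1\tilde F_1$ may be replaced by $\hat R_0\tilde F_0$. What remains of the $F$ terms is the limit of
\[
\frac{E_p[wF_0]}{\kappa\psi_0}=\frac{E_p[L_0F_0]}{\kappa\psi_0}.
\]
Since $\Delta F'_0=0$, this does not depend on the value of $\lambda$ used to define $F_0$. So we may use the untruncated value, for which $\tilde F_0=0$. We obtain $X_0/\kappa=-\cT(p,u)$, where
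\[
\cT(p,u)=f(u)e+\Pi(\lambda)f(p)-a(\bar R(p)-\bar R(u)).
\]
Let $\lambda(s)$ be the log-odds of $s$ minus those of $u$. Then $e=\int_u^p\lambda(s)ds$ and $\Pi(\lambda)=\lambda a-e$. By (\ref{Rf}), $\bar R(p)-\bar R(u)=\lambda f(p)-\int_u^p\lambda f'$. Therefore
\begin{equation}\label{tartar}
\cT(p,u)=\frac12\int_u^p\!\!\int_u^p(\lambda(s)-\lambda(s'))(f'(s)-f'(s'))\,ds\,ds'=\frac{f''}{12\chi}a^4+O(|a|^5).
\end{equation}
By (A3), $\cT$ is positive for all $p\ne u$ in $[0,1]$. Compactness gives the claim for far sites.

{\bf Near sites.} No truncation occurs here, and all quantities are smooth in $\pi_0$. Write $\approx$ for equality up to $\kappa$ times an error of the size allowed in the lemma. With $t=|v|+d+\kappa\gamma$, the allowed errors include
\[
|a|^5,\quad|a|^3|v|,\quad(|a|+t+\kappa)t^2,\quad(a^2+t)(d+\kappa\gamma+v^2),\quad\kappa a^2|v|,\quad\kappa|a|^3,\quad\kappa\gamma|a| .
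\]
In particular, a term of order $\kappa v^2$ need only be computed with $p=u$, with constant $u$, and to first order in $\kappa$.

Put $\xi_x=\eta_x-p$, $H=\xi_2+\dots+\xi_r$ and $G'=\sum_{2\le x<y\le r}\xi_x\xi_y$. Condition on $\cF_1$. Up to errors $O(d+\kappa\gamma+v^2)$, the definition of $d$ gives four facts:
\begin{itemize}
\item the density of $(\eta_2,\dots,\eta_r)$ relative to $\nu^{\lambda_0}$ is $1+\sigma(\xi_1H+G')$;
\item its density relative to $\nu^{\lambda_1}$ is $1+\sigma G'$;
\item $\lambda_1-\lambda_0=\sigma\xi_1$;
\item $p_r-u_{r+1}^{\lambda_1}=\chi\sigma H$.
\end{itemize}
We also have the exact decomposition
\begin{align*}
\psi_0-\psi_1+\tilde F_0-\tilde F_1={}&(\psi_1-\psi_0)\Bigl(\sum_{x=2}^ri_x^0-1\Bigr)-(\psi_r-\psi_1)\,i^1_{r+1}\\
&+\sum_{x=2}^r(\psi_{x-1}-\psi_1)\log\frac{\nu^{\lambda_1}(\eta_x)}{\nu^{\lambda_0}(\eta_x)} .
\end{align*}
Multiply by $\hat R_1/\psi_0$ and take the expectation given $\cF_0$. Call the three resulting terms I, II and III.

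{\it Term I.} The sum $\sum_{x=2}^ri_x^0$ is the logarithm of the first density above, which we call $1+\phi$. Since $(1+\phi)(\log(1+\phi)-1)=-1+\phi^2/2+O(\phi^3)$, there is no term linear in $\phi$. By (\ref{rec}), $\psi_1/\psi_0-1=-k_1(\xi_1+a)$. Thus
\[
{\rm I}\approx ka(\bar R(p)-\bar R(u))-\tfrac12\kappa\sigma^2E_p[\xi_1\hat R_1(\xi_1H+G')^2].
\]
Let $\chi'=1-2p$. Then $\xi_x^2=\chi+\chi'\xi_x$, so $E_p\xi_1^3=\chi\chi'$ and $2G'=H^2-(r-1)\chi-\chi'H$. Also $E_p[\hat R_1H]=f$ by (\ref{Rf}). Hence
\[
{\rm I}\approx ka(\bar R(p)-\bar R(u))-\tfrac12\kappa\sigma^2\chi\bigl(E_p[\hat R_1H^3]-(r-1)\chi f\bigr).
\]

{\it Term II.} Given $\cF_r$, the mean of $i^1_{r+1}$ is the relative entropy of $p_r$ with respect to $u_{r+1}^{\lambda_1}$. To leading order this is $\chi\sigma^2H^2/2$. So
\[
{\rm II}\approx\tfrac12\kappa\sigma^2\chi\,E_p[\hat R_1H^3].
\]

{\it Term III and the $\cS$ terms.} To second order in $\lambda_1-\lambda_0$, the logarithm in III is
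\[
(\lambda_1-\lambda_0)(\eta_x-u_x^{\lambda_1})+\chi(\lambda_1-\lambda_0)^2/2 .
\]
Integrate it against the second density above. The part that contains $\sigma G'$ is, to leading order, a constant multiple of $\kappa\sigma^2\xi_1$, which has mean zero. Therefore
\[
{\rm III}\approx E\Bigl[\frac{\psi_1}{\psi_0}(\lambda_1-\lambda_0)S_1(\lambda_1)\Bigm|\cF_0\Bigr]+\tfrac12\sigma^2\chi^2S^0,
\qquad S^0=E_p\Bigl[\hat R_1\sum_{x=2}^r\Bigl(\frac{\psi_{x-1}}{\psi_1}-1\Bigr)\Bigr].
\]
Next, $\cS_1(\lambda)-\cS_0(\lambda)=O(\kappa^2\gamma|a|)$ and $E[\psi_1|\cF_0]=\psi_0(1-k_1a)$. Expand $\cS_1(\lambda_1)-\cS_1(\lambda_0)$ around $\lambda_1$. Its linear term cancels the first term of III exactly. So III and the two $\cS$ terms add up to
\[
\approx ka\,\cS_1(\lambda)+\tfrac12\sigma^2\chi\,(S_1'(0)+\chi S^0).
\]
Let $M_1=E_p[\hat R_1\sum_{x=2}^r(x-2)\xi_x]$. To first order in $\kappa$,
\[
\psi_{x-1}/\psi_1-1=-\kappa\bigl(\xi_2+\dots+\xi_{x-1}+(x-2)a\bigr).
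\]
By (\ref{second}) this gives $S_1(\lambda)=-\kappa(\chi^2\bar R''/2+aM_1)$. Using $\partial_\lambda=\chi\partial_p$ and (\ref{Rf}), we find at $p=u$
\[
S_1'(0)=-\kappa\chi\bigl(\tfrac12\chi f''+f+M_1\bigr),\qquad S^0=-\kappa\bigl((r-2)f-M_1\bigr).
\]
All terms of order $\kappa v^2$ found so far add up to
\[
\tfrac12\kappa\sigma^2\chi^2\bigl\{(r-1)f-\tfrac12\chi f''-f-(r-2)f\bigr\}=-\kappa\,\frac{f''}{4\chi}\,v^2 .
\]

{\it The $\bar F$ term.} By (\ref{second}) it is
\[
\approx-\Pi(\lambda)\bigl(A(p)+\tfrac12vA''(p)\bigr)\approx-\Pi(\lambda)A(p)-\kappa\,\frac{f''}{4\chi}\,a^2v .
\]

{\it Terms without $v$.} These add up to
\[
\Theta=-A(u)e-\Pi(\lambda)A(p)+ka\bigl(\bar R(p)-\bar R(u)+\cS_1(\lambda)\bigr).
\]
Each summand is $O(\kappa a^2)$, so we may take $u$ constant. The function $\Theta/\kappa$ is smooth in $(a,\kappa)$ and equals $-\cT$ at $\kappa=0$. For every $\kappa$, the coefficient of $a^2$ in $\Theta$ is
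\[
\{-A(u)+k(f(u)+S_1(0))\}/\chi .
\]
This vanishes, because by (\ref{Rf}) and (\ref{Au})
\[
k(f(u)+S_1(0))=kE_u\Bigl[\hat R_0\sum_{x=1}^{r-1}\varpi_{x-1}(\eta_x-u)\Bigr]=E_u[\hat R_0(1-\varpi_{r-1})]=A(u).
\]
Hence $\Theta=-\kappa\cT+O(\kappa^2|a|^3)$. Now (\ref{tartar}) completes the proof. \qed

\subsection{Conclusion}
We differentiate $Z=\sum_zm_zE\psi_z$. A move in $B_z$ changes $\sum_xm_x\psi_x$ by $O(\kappa\psi_z)$. By (\ref{young}), $|q-c\mu|\le C\gamma c\mu+\gamma^{-1}\ent(q|c\mu)$. So replacing $q$ by $c\mu$ costs $O(\kappa\gamma Z+\Lambda\cK/\gamma)$. Freezing $m$ and $u$ on each block, and dropping $\dot m$, costs $O(\kappa\gamma Z)$.

With $u=u_{z+1}$, and with $\pi_z$ shifted to the origin, define
\[
\kappa Y_z=E_{\pi_z}\Bigl[L_0\sum_{x=1}^r\varpi_{x-1}\Bigr]-A(u)-A'(u)a_z .
\]
Since $E[\psi_za_z]=E[\psi_z-\psi_{z+1}]/k_{z+1}$, summation by parts shows that $\av{mA'(u)a}=O(\kappa\gamma Z)$. Together with (\ref{Phis}), this gives
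\begin{equation}\label{Zder}
\partial_sZ=\kappa\av{mY}+O(\kappa\gamma Z+\Lambda\cK/\gamma).
\end{equation}
At every site,
\[
Y=f(p)-f(u)-f'(u)a+O(\kappa a^2+\|\pi_z-\nu_p\|).
\]
Thus $|Y|\le C(a^2+|v|+d)$. Schwarz's inequality and Lemma \ref{static} now give (\ref{k2}).

At near sites (\ref{second}) gives the finer statement
\[
Y=\tfrac12f''(u)(a^2+v)+O(\e_0(a^2+|v|)+d).
\]
We claim that the constants $\e_0$, $\e_1$ and $t_*>0$ can be chosen, in this order, so that for all $0\le t\le t_*$ and at all sites
\begin{equation}\label{pos}
-X/\kappa+tmY-\tfrac t2(e-tm)\ge c(a^4+v^2)-C(d^2+\gamma^2).
\end{equation}
At a near site put $\tau=t/f''(u)$. By Lemma \ref{local}, the leading part of the left side is $f''/\chi$ times
\[
\frac{a^4+3a^2v+3v^2}{12}+\frac{\tau a^2}4+\frac{\tau v}2+\frac{\tau^2}2=\frac14\Bigl(v+\frac{a^2}2+\tau\Bigr)^2+\frac{a^4}{48}+\frac{\tau^2}4 .
\]
This is positive definite in $(a^2,v,\tau)$, so it absorbs the errors when $\e_0$ is small. At a far site the left side of (\ref{pos}) is at least $c(\e_0)-Ct_*$. At a bad site it is bounded, and $d=1$. This proves the claim.

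By (\ref{prod}), (\ref{Zder}) and (\ref{negl}),
\[
Z\,\partial_s\bar e\le-\cJ/4+\av X-\kappa\bar e\av{mY}+\kappa\cdot\mbox{negligible}+C\bar e\Lambda\cK/\gamma .
\]
Suppose first that $\bar e\le t_*$. Apply (\ref{pos}) with $t=\bar e$, and note that $\av{e-\bar em}=0$. This gives (\ref{k1}).

Suppose next that $\bar e>t_*$, so that $Q\ge c$. By convexity of $f$, the positive part of $-\av{mY}$ is at most $C\kappa Z+C\av{\|\pi_z-\nu_{p_z}\|}$. Since $Z\le CQZ$, Lemma \ref{static} shows that this is negligible. Now (\ref{pos}) with $t=0$ gives (\ref{k1}). Proposition \ref{key} is proved. \qed

\section{Estimates for the Hopf-Lax prediction}

We begin by integrating the differential inequality. Given a starting time $s_0\ge0$, put
\[
\gamma(s)=\kappa^2+\frac\theta{T-s}+\frac\theta{s-s_0+\theta},\qquad\beta(s)=\frac{\Lambda\cK}{\gamma Z}.
\]

\begin{lm}\label{ode}
Let $s_0\le s_1\le s_2\le T_1\le T-\theta$, and suppose $\int_{s_0}^{s_2}\beta\le1$. Then
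\[
\Bigl|\log\frac{Z(s_2)}{Z(s_1)}\Bigr|\le C\Bigl(1+\kappa^3T+\log\frac{T-s_1}{T-s_2}+\log\frac{s_2-s_0+\theta}{s_1-s_0+\theta}\Bigr).
\]
\end{lm}

{\it Proof.} Let $y=\bar e/\gamma$. We have $|\dot\gamma|\le\kappa\gamma^2$, $y(s_0)\le C$ and $y^2\le CQ/\gamma^2$. So (\ref{k1}) gives
\[
\dot y\le-c\kappa Q/\gamma+C\kappa\gamma+C(1+y)\beta .
\]
The first two terms have a negative sum when $y$ is large. Hence $y\le C$ on $[s_0,s_2]$. Integration then gives
\[
\int_{s_1}^{s_2}\kappa Q/\gamma\le C+C\int_{s_1}^{s_2}\kappa\gamma .
\]
Insert this in (\ref{k2}), using $\sqrt Q\le Q/\gamma+\gamma$. \qed

Say that an event has {\it overwhelming probability} if, for each $K$, its complement has probability $O(N^{-K})$. The bound is required to be uniform over initial configurations in $\cC_N$, over $x\in\ZZ$ and over $T\le N$. By (P2) and (P3), for every $\e>0$ we have, with overwhelming probability,
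\begin{equation}\label{triv}
|W(s)-W(s')|\le N^\e(1+|s-s'|)\qquad\mbox{for all }s,s'\le T .
\end{equation}

\subsection{Lower bound}

\begin{prop}\label{lower}
For all $\delta\in(0,1/2)$ and $\e>0$, with overwhelming probability
\[
\inf_{s\le T}W(s)\ge W(0)-N^\e(1+T)^{1/3}.
\]
\end{prop}

{\it Proof.} By (\ref{triv}) we may assume $T\ge N^{\e/2}$. Take $\theta=T^{1/3}$ and $s_0=0$. Let $\cG$ be the event that $\eta(s)\in\cC_M$ for $s\le T-\theta$.

By (P2) and (\ref{cost}), $\int\cK\le Ce^{-cN}$. On $\cG$ we have $|W(s)-W(0)|\le CN$. So by (\ref{psiW}) we may take $\Lambda=e^{CN/\theta}$, and $Z\ge e^{-CN/\theta}$. Thus $\int\beta\le1$ for large $N$.

Lemma \ref{ode} and (\ref{psiW}) give $Z(s)\le N^CZ(0)\le N^{C'}$. By Markov's inequality and (\ref{psiW}),
\[
\PP\bigl(W(s)<W(0)-\theta\log^2N\bigm|\cG\bigr)\le N^Ce^{-\log^2N}.
\]
Take the union over integers $s\le T-\theta$, and use (\ref{triv}) for the remaining times. \qed

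\subsection{Upper bound}
Lemma \ref{ode} also bounds $Z$ from below. On its own, this shows only that the height is low with some small probability. To get more, we apply the bound to the process conditioned on the height being too high.

\begin{prop}\label{upper}
For all $\delta\in(0,1/2)$ and $\e>0$, with overwhelming probability
\[
W(T)\le W(0)+N^\e(1+T)^{1/3}.
\]
\end{prop}

{\it Proof.} Fix $\delta_0$. Let ${\rm H}(a)$ be the statement that, for all $\delta>\delta_0$ and $\e>0$, the bound holds with exponent $a$ in place of $1/3$. By (\ref{triv}), ${\rm H}(1)$ is true. Because $\e$ is arbitrary and $T\le N$, the set of valid exponents is closed. So it suffices to show that ${\rm H}(a)$ with $1/3<a\le1$ implies ${\rm H}(a(1-b))$ for some $b>0$.

Choose $b>0$ with
\begin{equation}\label{b}
3a(1-b)\ge1+b+2C_1b,
\end{equation}
where $C_1$ is twice the constant of Lemma \ref{ode}. It depends only on the rates and $\delta_0$. Let $\e$ be small compared with $b$. For $T\le N^{2\e/b}$ the bound (\ref{triv}) suffices. Otherwise set
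\[
s_0=T^{1-b},\qquad\theta=N^\e s_0^a,\qquad\tau=s_0\vee\theta\le T^{1-b/2}.
\]
Note that $\theta\ge N^\e T^{1/3}$.

{\bf Step 1: the weight is spread out.} By Proposition \ref{lower}, with overwhelming probability
\begin{equation}\label{c1}
h(y,s)\ge\Phi^0(y,s)-\theta\qquad\mbox{for all $y$ and all }s\le T .
\end{equation}
We show that also, with overwhelming probability,
\begin{equation}\label{c2}
\sum_y\psi_y\ge c_\delta\sqrt{\theta s_0}\qquad\mbox{for }s_0\le s\le2s_0 .
\end{equation}

Let $y_0$ be a minimizer for $W(0)$, and let $\rho$ be the maximizer in $\Gamma_\delta(x_0-y_0,T)$. Fix $\delta'\in(\delta_0,\delta)$. Consider integers $z=y_0+sf'(\rho)+\iota$ with $|\iota|\le\sqrt{\theta s_0}$. Strict convexity of $f$ and the optimality of $\rho$ give
\begin{align*}
\Gamma_{\delta'}(z-y_0,s)&\le\rho(z-y_0)-sf(\rho)+C\iota^2/s,\\
\Gamma_\delta(x_0-z,T-s)&\le\rho(x_0-z)-(T-s)f(\rho)+C\iota^2/(T-s).
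\end{align*}
Adding these inequalities, we get $W^{\delta'}(0;z,s)\le\Phi^0(z,s)+C\theta$.

Apply ${\rm H}(a)$ with $\delta'$ at these points and at integer times, and use (P3) between integer times. With overwhelming probability, for each such $(z,s)$ there is $z'$ with
\[
h(z',s)+\Gamma_{\delta'}(z-z',0)\le\Phi^0(z,s)+C\theta .
\]
The slopes of $\Phi^0$ lie in $[\delta,1-\delta]$. So by (\ref{c1}) the left side is at least $\Phi^0(z,s)-\theta+(\delta-\delta')|z-z'|$. Therefore $|z-z'|\le C_\delta\theta$, and then $h(z,s)\le\Phi^0(z,s)+C_\delta\theta$. This proves (\ref{c2}).

{\bf Step 2: conditioning on failure.} Suppose that, for some $K$ and arbitrarily large $N$, there are data for which the event
\begin{equation}\label{fail}
W(T-\tau)\ge W(0)+\theta\log^2N
\end{equation}
has probability at least $2N^{-K}$. Let $\cG$ be the event that (\ref{fail}) holds, that $\eta(s)\in\cC_M$ up to time $T_1=T-\tau$, and that (\ref{c1}) and (\ref{c2}) hold up to that time. In the last two conditions we evaluate $\Phi^0$ and $\Phi$ at the integer part of $s$, and adjust constants, so that the constraints form a step function.

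Then $\PP(\cG)\ge N^{-K}$, so $\int\cK\le K\log N$. By (\ref{c1}) we may take $\Lambda=C$. By (\ref{c2}), $Z\ge c_\delta\sqrt{\theta s_0}$ on $[s_0,2s_0]$.

As long as $\int_{s_0}^s\beta\le1$, Lemma \ref{ode} with $s_1=2s_0$ gives
\begin{equation}\label{Zlow}
Z(s)\ge c_\delta\sqrt{\theta s_0}\;T^{-C_1b}.
\end{equation}
On the other hand, $\gamma\ge\theta/T$. So as long as (\ref{Zlow}) holds, (\ref{b}) gives
\[
\int_{s_0}^s\beta\le C_\delta K(\log N)\,\theta^{-3/2}T^{(1+b)/2+C_1b}\le C_\delta KN^{-3\e/2}\log N<1/2 .
\]
By continuity, (\ref{Zlow}) holds up to time $T-\tau$. But (\ref{fail}) and (\ref{psiW}) give $Z(T-\tau)\le CNe^{-\log^2N}$, which is a contradiction. Thus the complement of (\ref{fail}) has overwhelming probability.

{\bf Step 3: the last stretch.} By the Markov property at time $T-\tau$ and ${\rm H}(a)$, with overwhelming probability
\[
W(T)-W(T-\tau)\le N^\e(1+\tau)^a\le2N^\e\theta .
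\]
Together with Step 2, this gives $W(T)\le W(0)+N^{3\e}T^{a(1-b)}$. Hence ${\rm H}(a(1-b))$ holds. \qed

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{main}}
Take $x=0$. Empty the sites $y\le-[Vt]$ and fill the sites $y>[Vt]$. By (P1), this affects $h(0,t)-h(0,0)$ only with exponentially small probability. The new configuration lies in $\cC_N$ with $N=[Vt]+1$. After adding a constant to $h$, we have $W^\delta(0;0,t)=U_\delta(0,t)$ for every $\delta$, because the expression to be minimized increases outside $[-Vt,Vt]$.

Abbreviate $U=U(0,t)$, $U_\delta=U_\delta(0,t)$ and ${\cal E}=t^{1/3+\e}/3$. By Propositions \ref{lower} and \ref{upper}, with overwhelming probability $\eta(t)\in\cC_M$ and
\[
h(z,t)\ge W^\delta(0;z,t)-{\cal E}\quad\mbox{for }|z|\le M,\qquad W^{\delta/2}(t;0,t)\le U+{\cal E}.
\]
Taking $z=0$ gives $h(0,t)\ge U_\delta-{\cal E}$, which is the lower bound.

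For the upper bound, let $z$ be a minimizer for $W^{\delta/2}(t;0,t)$. Then $|z|\le M$. Note that $U_\delta\le W^\delta(0;z,t)+\Gamma_\delta(-z,0)$, and that
\[
\Gamma_0(y,0)-\Gamma_{\delta/2}(y,0)=\Gamma_{\delta/2}(y,0)-\Gamma_\delta(y,0)=\delta|y|/2 .
\]
Hence
\[
U+{\cal E}\ge h(z,t)+\Gamma_{\delta/2}(-z,0)\ge U_\delta-{\cal E}+\delta|z|/2 .
\]
The slopes of $h$ lie in $[0,1]$, so
\[
h(0,t)\le h(z,t)+\Gamma_0(-z,0)\le U+{\cal E}+\delta|z|/2\le U+(U-U_\delta)+3{\cal E}. 
\]
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{clt}}
Let $(x,t)$ range over a compact subset of $\RR\times(0,\infty)$. Since $b_n=o(n)$, statement (\ref{suff}) applies at all points $([nx],nt)$ with probability tending to one, for a fixed small $\delta$. Apply Theorem \ref{main} conditionally on the initial state. Take a union bound over integer points, and use (P3) between integer times. Uniformly in $(x,t)$, we obtain
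\begin{equation}\label{minform}
\zeta_n(x,t)=\inf_{|y-x|\le Vt}\Bigl\{\zeta_n(y,0)+\frac n{b_n}\Psi_{x,t}(y)\Bigr\}+o(1)
\end{equation}
in probability. Here
\[
\Psi_{x,t}(y)=\bar h_0(y)+\Gamma_0(x-y,t)-\bar h(x,t)
\]
is continuous and nonnegative, and it vanishes exactly on $I(x,t)$.

The infimum in (\ref{minform}) is a deterministic functional of $\zeta_n(\cdot,0)$. By Skorokhod's representation we may therefore assume that $\zeta_n(\cdot,0)\to\zeta_0$ locally uniformly. The infimum is then bounded, and it is at most $\inf_{I(x,t)}\zeta_n(\cdot,0)$. Near-minimizers $y$ satisfy $\Psi_{x,t}(y)=O(b_n/n)$.

Consequently, if $(x_n,t_n)\to(x,t)$, then near-minimizers for $(x_n,t_n)$ can accumulate only in $I(x,t)$. The same is true of points of $I(x_n,t_n)$. Thus the difference between the infimum at $(x_n,t_n)$ and $\inf_{I(x_n,t_n)}\zeta_n(\cdot,0)$ tends to zero in two cases: when $(x_n,t_n)=(x,t)$ for all $n$, and when $(x,t)$ is not a shock. Part (i) follows by compactness.

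For a fixed $t$, the minimizers are monotone in $x$, so only countably many $x$ are shock locations. Bounded convergence along an arbitrary sequence $t_n\to t$ gives part (ii). \qed

\end{document}
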